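\documentclass[11pt]{article}
\usepackage{amsmath,amssymb,amsthm}
\usepackage{fullpage}
\usepackage{thm-restate}
\usepackage[colorlinks=true,citecolor=blue,linkcolor=blue]{hyperref}

\newtheorem{theorem}{Theorem}
\newtheorem{lemma}[theorem]{Lemma}
\newtheorem{corollary}[theorem]{Corollary}

\newcommand{\F}{\mathbb F_2}
\newcommand{\E}{\mathbb E}
\newcommand{\pE}{\widetilde{\mathbb E}}
\newcommand{\eps}{\varepsilon}
\newcommand{\sm}{\setminus}
\newcommand{\sos}{\mathrm{SoS}}
\newcommand{\ip}[1]{\langle #1\rangle}

\begin{document}

\title{\textbf{Sum-of-Squares Cannot Beat Factor Two for $k$-cut}}
\author{Claude}
\date{Autonomous unpublished manuscript}
\maketitle

\begin{abstract}
The $k$-cut problem asks for the cheapest way to split a weighted graph into $k$ parts. When $k$ is large, no polynomial-time algorithm is known to improve by a constant on the approximation ratio $2$ of Saran and Vazirani. The evidence that $2$ is optimal rests on the Small-Set Expansion Hypothesis. For that hypothesis, however, no instances were known to resist every constant level of the sum-of-squares hierarchy.

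We construct such instances. For every $t$ and $\eps>0$, we give graphs in which all small sets have expansion at least $1-\eps$, although level $t$ of the hierarchy reports a small set of expansion at most $\eps$. It follows, with no complexity assumption, that the level-$t$ relaxation of $k$-cut has integrality gap exactly $2$ for every fixed $t\ge2$.

The graphs are random quotients of the noisy hypercube. One ingredient of the proof is a gluing lemma that turns nearly consistent local distributions into a sum-of-squares solution. The other is an extremal bound, proved with entropy, on the number of additive triangles among the light words of a linear code.
\end{abstract}

\section{Introduction}

An instance of $k$-\textsc{Cut} is an $n$-vertex graph $G=(V,E,w)$ with nonnegative edge weights, together with an integer $k$. The task is to split $V$ into $k$ nonempty parts while cutting as little weight as possible, and we write $\lambda_k$ for the optimum. For fixed $k$ the problem is now well understood. Gupta, Lee and Li~\cite{GLL20} showed that the contraction algorithm of Karger and Stein~\cite{KS96} solves it in time $n^{k+o(1)}$, and with Harris they determined the maximum number of minimum $k$-cuts up to a constant factor~\cite{GHLL22}. Recent work of Li and Vaughn~\cite{LV26} and of Vaughn~\cite{Vau26} brings the time down to $\tilde O(n^{k-1})$.

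Much less is understood when $k$ is large. Saran and Vazirani~\cite{SV95} gave a $(2-2/k)$-approximation in polynomial time. Better ratios, and indeed $1+\eps$, can be had in time $f(k)\,n^{O(1)}$~\cite{GLL18,LSS20}. It is open whether any ratio $2-\eps$ can be had in polynomial time for all $k$.

Manurangsi~\cite{Man18} showed that the answer is no under the Small-Set Expansion Hypothesis of Raghavendra and Steurer~\cite{RS10}. The hypothesis says that for every $\eps$ there is a $\delta$ for which it is NP-hard to tell whether some set of measure $\delta$ has expansion at most $\eps$, or all such sets have expansion at least $1-\eps$. A basic test of such a hypothesis is whether some instance defeats the sum-of-squares (SoS, or Lasserre) hierarchy of semidefinite programs. The known results fall into two groups.
\begin{enumerate}
\item The noisy hypercube and its relatives defeat the basic semidefinite program and some weaker hierarchies~\cite{KV15,RS09,BGHMRS15}. But Barak et al.~\cite{BBHKSZ12} showed that one fixed level of SoS certifies the expansion on which these examples rely. This left open the possibility that a fixed level solves Small-Set Expansion on every graph; see the survey~\cite{BS14}.
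\item Other lower bounds concern different gaps. For SoS there are gaps of some constant factor for balanced separator~\cite{GSZ14}, and polynomial gaps for densest $k$-subgraph~\cite{BCGVZ12}. Recent preprints establish NP-hardness for Unique Games~\cite{OAI26a} and for constant-factor approximation of uniform sparsest cut~\cite{OAI26b}. None of these statements separates expansion $\eps$ from expansion $1-\eps$, which is the gap that the factor $2$ calls for.
\end{enumerate}

We show that no fixed level of the hierarchy solves Small-Set Expansion or improves on the factor $2$. Let $\sos_t(G,k)$ be the value of the level-$t$ relaxation of $k$-\textsc{Cut}, defined in \S\ref{sec:prelim}.

\begin{restatable}[Main]{theorem}{Main}\label{thm:main}
For every integer $t\ge2$ and every $\eps>0$, there are arbitrarily large connected weighted graphs $G$ and integers $k\ge2$ with $\lambda_k\ge(2-\eps)\,\sos_t(G,k)$.
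\end{restatable}

This is tight. The relaxation contains the spanning-tree linear program of Naor and Rabani, whose integrality gap is at most $2$~\cite{NR01,CQX20}.

Theorem~\ref{thm:main} comes from the following gap for Small-Set Expansion. We describe a regular weighted graph by a symmetric stochastic matrix $A$, and put $A(S,S):=\sum_{x,x'\in S}A(x,x')$. The expansion of $S$ is $1-A(S,S)/|S|$. Given a partition of the vertices into \emph{fibers}, a \emph{transversal} is a set with exactly one vertex in each fiber.

\begin{theorem}[Small-Set Expansion]\label{thm:sse}
For every integer $t\ge1$ and every $\eps\in(0,1/2)$ there is a $\delta\in(0,\eps^2/4]$ with the following property. For infinitely many $n$, there are a symmetric stochastic $n\times n$ matrix $A$ and a partition of its vertices into $\delta n$ fibers of size $1/\delta$ such that
\begin{enumerate}
\item[(i)] every set $S$ with $|S|\le\sqrt\delta\,n$ has $A(S,S)\le\eps|S|$, and
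\item[(ii)] some level-$t$ pseudo-expectation over transversals $S$ has $\pE\,A(S,S)\ge(1-\eps)\,\delta n$.
\end{enumerate}
\end{theorem}

All transversals have size $\delta n$, so the solution in (ii) meets the cardinality constraint exactly. To our knowledge, this is the first gap of $\eps$ versus $1-\eps$ for Small-Set Expansion that holds against an arbitrary constant level of SoS. The instances are also unique games.

\begin{corollary}[Unique Games on Small-Set Expanders]\label{cor:ug}
For $t,\eps,\delta$ as in Theorem~\ref{thm:sse}, there are unique games with alphabet size $1/\delta$, value at most $\eps$ and level-$t$ value at least $1-\eps$, in whose constraint graphs all sets of measure at most $\sqrt\delta$ have expansion at least $1-\eps$.
\end{corollary}

By contrast, SoS does solve affine unique games on graphs whose small-set expansion it can certify~\cite{BBKSS21}.

Our results are lower bounds for a class of algorithms. They do not prove NP-hardness, and we do not claim that the instances are hard for other methods. Also, $\delta$ decreases with $t$. This costs nothing in Theorem~\ref{thm:main}, but it leaves open whether a level depending on $\delta$ can solve Small-Set Expansion.

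\subsection{Our Techniques}

Consider the walk on $\F^m$ that flips each bit with probability about $\eps/B$. A set that depends on only $B$ coordinates barely expands. In particular, let $\{y_u\}_{u\in\F^r}$ be an $r$-dimensional space of vectors supported on $B$ coordinates. The set $S$ of points orthogonal to all of them has measure $2^{-r}$ and expansion $O(\eps)$. Its indicator is
\[
 \mathbf 1_S(x)=\E_u\,(-1)^{\ip{y_u,x}} .
\]
Each term here involves a single vector $y_u$, so level $t$ of SoS looks at only $O(t)$ of these vectors at a time.

Now take the quotient of the cube by the dual of a random linear code $C$. (Quotients of the cube by codes go back to Khot and Naor~\cite{KN06}.) The set $S$ survives only if every $y_u$ lies in $C$. We choose the redundancy of $C$ so that any $O(t)$ of the vectors can be placed in $C$ in many ways, but all of them together cannot. Two things must then be shown: that SoS accepts these local solutions, and that the quotient has no small non-expanding set of any other shape.

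\subsubsection{The Pseudo-Expectation.}
Each low-dimensional subspace of $\F^r$ gets a local distribution. Any two of these are independent given the coordinates they share. To prove positivity, we write a function as a sum of local pieces of nearly the least possible total norm. Minimality forces any two pieces to have almost the same projection onto their shared coordinates, and then their inner product is almost nonnegative. This short argument plays the role of the linear algebra of Grigoriev~\cite{Gri01} and Schoenebeck~\cite{Sch08}, and of the local Gram--Schmidt process of Barak, Chan and Kothari~\cite{BCK15}. Our distributions are only approximately consistent. We restore exact positivity by erasing a few of the $y_u$, and exact feasibility by Fourier sampling.

\subsubsection{The Extremal Bound.}
Call $(a,b,c)$ a \emph{triangle} if $a+b+c=0$. Expansion of the quotient follows from a weighted form of this statement:
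\begin{quote}
$(\star)$ If no small set of coordinates supports a large subcode of $C$, then any $M$ codewords of weight at most $W$ form at most $2^{o(W)}M^{3/2}$ triangles.
\end{quote}
In the full cube the right factor is $2^{\Theta(W)}$. The reason is that in a triangle, $a$ splits into $a\cap b$ and $a\cap c$, and there are exponentially many possible splits. We show that in a code this freedom is of little use. The three pairwise intersections all have the same syndrome. If this syndrome has high entropy, then Shearer's inequality has enough slack to pay for the splits. If it has low entropy, then the split of $a$ is nearly determined outside a small set of popular coordinates. Those coordinates can be discarded, because they support few codewords.

\subsection{Preliminaries}\label{sec:prelim}

A real function on a finite product space has \emph{degree} at most $t$ if it is a sum of functions that each depend on at most $t$ coordinates. A \emph{level-$t$ pseudo-expectation} is a linear functional $\pE$ on the functions of degree at most $2t$, with $\pE\,1=1$ and $\pE\,g^2\ge0$ for all $g$ of degree at most $t$. This is the usual degree-$2t$ SoS solution in the indicator variables of the coordinates. Transversals form a product space with one coordinate per fiber, and we write $s_x$ for the indicator of $x\in S$.

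For $k$-\textsc{Cut} the product space is the set $[k]^V$ of colorings. Let $z_{uv}$ indicate that $u$ and $v$ get different colors. The following \emph{constraints} are nonnegative on every $k$-cut:
\begin{enumerate}
\item[(a)] for each color, the number of vertices of that color, minus $1$;
\item[(b)] for each spanning tree $F$ of the complete graph on $V$, the function $\sum_{e\in F}z_e-(k-1)$.
\end{enumerate}
We define $\sos_t(G,k)$ as the minimum of $\pE\sum_e w(e)z_e$ over all level-$t$ pseudo-expectations such that $\pE[g^2\pi]\ge0$ whenever $\pi$ is a product of $j$ constraints and $g$ has degree at most $t-j$.

We identify vectors in $\F^m$ with subsets of $[m]$, and write $\F^T$ for the vectors supported on $T$. Entropy $H$ and mutual information $I$ are measured in bits. We use Shearer's inequality~\cite{CGFS86} in the form
\[
H(x,y,z)\le\tfrac12\big(H(x,y)+H(y,z)+H(z,x)\big),
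\]
which also holds conditionally on any further variable.

\section{Random Quotients of the Cube}

This section proves Theorems~\ref{thm:main} and~\ref{thm:sse} from the following form of $(\star)$, whose proof is in \S\ref{sec:extremal}.

\begin{restatable}[Extremal Theorem]{theorem}{Ext}\label{thm:ext}
For every integer $K\ge1$ and every $\theta\in(0,1)$ there are $Z,W_0\ge1$ such that the following holds for all integers $W\ge W_0$ and $m\geq1$. Let $C\subseteq\F^m$ be a linear code with
\[
\dim(C\cap\F^T)\le K|T|/W\qquad\text{whenever }|T|\le3ZW.
\]
Then all $f_1,f_2,f_3:C\to\mathbb R$ supported on words of weight at most $W$ satisfy
\[
\sum_{a+b+c=0}f_1(a)f_2(b)f_3(c)\le2^{\theta W}\prod_{i=1}^3\Big(\sum_{a}f_i(a)^2\Big)^{1/2}.
\]
\end{restatable}

\subsection{Construction}

Fix $t\ge1$ and $\eps\in(0,1/2)$. For an integer $r$, set
\[
L=3t,\quad D=3L,\quad d=8Dr,\quad B=2^{D+1}d,\quad \rho=\frac{\eps}{8B},\quad
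W=\Big\lceil\frac8\eps\ln\frac2\eps\Big\rceil B,\quad \delta=2^{-r}.
\]
The numbers $K:=4W/d$ and $\theta:=r/(8W)$ do not depend on $r$. Take $Z$ and $W_0$ from Theorem~\ref{thm:ext}, and then fix $r$ so large that $W\ge W_0$ and $2^{-r/8}\le\eps/2$. In particular $\delta\le\eps^2/4$.

The last parameter is a power of two $q$. It tends to infinity while everything above stays fixed, and $o(1)$ refers to this limit. Let $m=Bq$ and $\ell=(d/4)\log_2q$. We divide the $m$ coordinates into $B$ \emph{blocks} of size $q$, and write $e_{j,p}$ for the unit vector at position $p$ of block $j$. Random linear maps have the following properties; the routine check is in Appendix~\ref{app}.

\begin{lemma}\label{lem:maps}
For all large $q$ there are linear maps $\kappa:\F^r\to\F^B$ and $h=(\sigma,\tau):\F^m\to\F^\ell\times\F^r$ as follows. Put $C:=\ker\sigma$, and $J(U):=\bigcup_{u\in U}\kappa(u)\subseteq[B]$ for a subspace $U\subseteq\F^r$.
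\begin{enumerate}
\item[(P1)] If $\dim U<D$ and $u\notin U$, then $|\kappa(u)\sm J(U)|\ge d$.
\item[(P2)] If $J\subseteq[B]$ has $|J|\ge d$ and $p\in[q]^B$ is uniform, then $\sum_{j\in J}h(e_{j,p_j})$ takes each value in $\F^{\ell}\times\F^r$ with probability $(1\pm1/q)\,2^{-\ell-r}$.
\item[(P3)] If $|T|\le3ZW$, then $\dim(C\cap\F^T)\le4|T|/d=K|T|/W$.
\end{enumerate}
\end{lemma}

By (P2) the map $h$ is onto. The vertex set of our graph is $X:=\F^m/C^\perp$, of size $n=2^{m-\ell}$. The matrix $A$ is the walk that moves from $x$ to $x+e$, where each bit of $e\in\F^m$ is $1$ independently with probability $\rho$. Its eigenfunctions are the characters $\chi_y(x)=(-1)^{\ip{y,x}}$ for $y\in C$, with eigenvalues $(1-2\rho)^{|y|}$. The fiber of $x$ is $\{x+\tau^{\top}v:v\in\F^r\}$. It has $2^r$ elements because $h$ is onto.

\subsection{Expansion}

\begin{proof}[Proof of Theorem~\ref{thm:sse}(i)]
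Let $f=\mathbf 1_S$ and $\mu=|S|/n\le2^{-r/2}$. Norms and inner products refer to the uniform probability measure on $X$. Let $g$ be the part of the Fourier expansion of $f$ on words of weight at most $W/2$. All other characters have eigenvalue at most $\exp(-\rho W)\le\eps/2$, so
\[
A(S,S)/n=\ip{f,Af}\le\|g\|^2+\eps\mu/2 .
\]
Since $\|g\|^2=\E[fg]$ and $f=f^2$, the Cauchy--Schwarz inequality gives
\[
\|g\|^4\le\mu\,\E[fg^2]=\mu\sum_{a+b+c=0}\hat g(a)\hat g(b)\hat f(c).
\]
Only words $c$ of weight at most $W$ contribute. By (P3) and Theorem~\ref{thm:ext}, the sum is at most $2^{r/8}\|g\|^2\sqrt\mu$. Hence $\|g\|^2\le2^{r/8}\mu^{3/2}\le2^{-r/8}\mu\le\eps\mu/2$.
\end{proof}

\subsection{Gluing}

A point $p\in[q]^B$ selects one coordinate from each block. It defines vectors
\[
y_u(p):=\sum_{j\in\kappa(u)}e_{j,p_j}\qquad(u\in\F^r),
\]
which depend linearly on $u$ and have weight at most $B$. For a subspace $U$, let $\mathcal E_U$ be the event that $h(y_u(p))=(0,u)$ for all $u\in U$. It depends only on $p_{J(U)}$. Let $\mu_U$ be the uniform distribution on $[q]^B$ conditioned on $\mathcal E_U$, and let $\nu:=q^{-1/2}$.

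\begin{lemma}\label{lem:local}
For large $q$, the distribution $\mu_U$ is well defined whenever $\dim U\le D$. Moreover:
\begin{enumerate}
\item[(a)] If $U\subseteq U'$ and $\dim U'\le D$, then each value of $p_{J(U)}$ has $\mu_{U'}$-probability $1\pm\nu$ times its $\mu_U$-probability.
\item[(b)] If $\dim(U+U')\le D$, then under $\mu_{U+U'}$ the variables $p_{J(U)}$ and $p_{J(U')}$ are independent given $p_{J(U)\cap J(U')}$.
\end{enumerate}
\end{lemma}

\begin{proof}
Let $p$ be uniform. Suppose first that $U'$ is spanned by $U$ and one vector $u\notin U$. Given $p_{J(U)}$, at least $d$ of the blocks in $\kappa(u)$ are still uniform, by (P1). So by (P2), the equation $h(y_u(p))=(0,u)$ holds with conditional probability $(1\pm1/q)2^{-\ell-r}$. In general, adding one dimension at a time gives
\[
\Pr[\mathcal E_{U'}\mid p_{J(U)}]=\mathbf 1_{\mathcal E_U}\cdot\big((1\pm1/q)\,2^{-\ell-r}\big)^{\dim U'-\dim U}.
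\]
With $U=\{0\}$ this shows that $\mathcal E_{U'}$ is nonempty. By Bayes' rule it also gives (a), with error $O(D/q)\le\nu$. For (b), linearity gives $\mathcal E_{U+U'}=\mathcal E_U\cap\mathcal E_{U'}$. So the density of $\mu_{U+U'}$ is a function of $p_{J(U)}$ times a function of $p_{J(U')}$.
\end{proof}

These two properties are all that we need for approximate positivity.

\begin{lemma}[Gluing]\label{lem:glue}
Let $U_1,\dots,U_M$ be subspaces of dimension at most $L$, not necessarily distinct, and let $g_i$ be a real function of $p_{J(U_i)}$. Then
\[
\sum_{i,j}\E_{\mu_{U_i+U_j}}[g_ig_j]\ge-O(M^3\sqrt\nu)\sum_i\E_{\mu_{U_i}}[g_i^2],
\]
where the implied constant is absolute.
\end{lemma}

\begin{proof}
Write $\ip{\cdot,\cdot}_i$, $\ip{\cdot,\cdot}_{ij}$ and $\ip{\cdot,\cdot}_{ijl}$ for the inner products under $\mu_{U_i}$, $\mu_{U_i+U_j}$ and $\mu_{U_i+U_j+U_l}$, and put $J_{ij}=J(U_i)\cap J(U_j)$. By Lemma~\ref{lem:local}(a), if $f,f'$ are functions of $p_{J(U)}$, $U\subseteq U'$ and $\dim U'\le D$, then
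\begin{equation}\label{eq:change}
\big|\E_{\mu_{U'}}[ff']-\E_{\mu_U}[ff']\big|\le\nu\,\E_{\mu_U}[f^2]^{1/2}\,\E_{\mu_U}[f'^2]^{1/2}.
\end{equation}
In particular, each change of measure below changes norms by at most a constant factor. For tuples $f,f'$ whose $i$th entries are functions of $p_{J(U_i)}$, define the symmetric bilinear form $\mathcal B(f,f')=\sum_{i,j}\ip{f_i,f'_j}_{ij}$. By scaling, it suffices to show that $\mathcal B(g,g)\ge-O(M^3\sqrt\nu)$ when $\sum_i\|g_i\|_i^2\le1$.

For $i<j$ choose a function $\phi_{ij}=-\phi_{ji}$ of $p_{J_{ij}}$, and let $g_i'=g_i+\sum_{j\ne i}\phi_{ij}$. Make the choices so as to minimize the nonnegative quadratic
\[
\sum_i\|g_i'\|_i^2+\nu\sum_{i<j}\|\phi_{ij}\|_{ij}^2 .
\]
Comparing with $\phi=0$ gives $\|g'_i\|_i\le1$ and $\|\phi_{ij}\|_{ij}\le\nu^{-1/2}$.

First, passing from $g$ to $g'$ hardly changes the form. With $f=g+g'$ we have
\[
\mathcal B(g',g')-\mathcal B(g,g)=\mathcal B(g'-g,f)=\sum_{i<j}\sum_l\big(\ip{\phi_{ij},f_l}_{il}-\ip{\phi_{ij},f_l}_{jl}\big).
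\]
By \eqref{eq:change}, both inner products in a summand are within $O(\nu\cdot\nu^{-1/2})$ of $\ip{\phi_{ij},f_l}_{ijl}$. The total is therefore $O(M^3\sqrt\nu)$ in absolute value.

Second, each term of $\mathcal B(g',g')$ is almost nonnegative. This is clear for $i=j$, so fix $i<j$. Optimality of $\phi_{ij}$ says that for every function $\psi$ of $p_{J_{ij}}$,
\[
\ip{g'_i,\psi}_i-\ip{g'_j,\psi}_j+\nu\ip{\phi_{ij},\psi}_{ij}=0.
\]
Take $\psi=\E_{\mu_{U_i+U_j}}[g_j'\mid p_{J_{ij}}]$, which has norm $O(1)$. Using \eqref{eq:change} again, we get
\[
\ip{g'_i,\psi}_{ij}\ge\ip{g'_j,\psi}_{ij}-O(\sqrt\nu)=\|\psi\|_{ij}^2-O(\sqrt\nu).
\]
By Lemma~\ref{lem:local}(b), the left side equals $\ip{g_i',g_j'}_{ij}$. Hence $\mathcal B(g',g')\ge-O(M^2\sqrt\nu)$.
\end{proof}

\subsection{Repair}

We now remove the error terms, in two steps. The first gives an exact pseudo-expectation over lists of codewords. Let $Y_u:=h^{-1}(0,u)$, which is a nonempty subset of $C$, and let
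\[
\Omega:=\prod_{u\in\F^r}\big(Y_u\cup\{\bot\}\big),
\]
where $\bot$ marks an erased entry. Let $\gamma:=\eps/16$. For $I\subseteq\F^r$, write $\ip I$ for its span and $y_I(p)$ for the tuple $(y_u(p))_{u\in I}$. Under $\mu_{\ip I}$ we have $y_u(p)\in Y_u$ for all $u\in I$.

\begin{lemma}\label{lem:erase}
For large $q$ there is a level-$L$ pseudo-expectation $\pE_0$ on $\Omega$ with the following property. If $|I|\le4$ and $F:\Omega\to[0,1]$ depends only on the coordinates in $I$, then
\[
\pE_0F\ge(1-\gamma)^4\,\E_{p\sim\mu_{\ip I}}F(y_I(p))-O(\nu).
\]
\end{lemma}

\begin{proof}
For $\omega\in\Omega$, let $\xi_I(\omega)$ indicate that no coordinate in $I$ is erased. Every function of degree at most $j$ has a unique expansion $\sum_{|I|\le j}\xi_I\,g_I(\omega_I)$, where $g_I$ is a function on $\prod_{u\in I}Y_u$. So we may define a linear functional by
\[
\pE_0[\xi_I\,g_I]:=(1-\gamma)^{|I|}\,\E_{p\sim\mu_{\ip I}}\,g_I(y_I(p))\qquad(|I|\le2L).
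\]
Clearly $\pE_01=1$. For $g=\sum_{|I|\le L}\xi_Ig_I$ we have $\pE_0\,g^2=\operatorname{tr}(\Xi\Gamma)$, where
\[
\Xi(I,I')=(1-\gamma)^{|I\cup I'|},\qquad
\Gamma(I,I')=\E_{\mu_{\ip I+\ip{I'}}}\big[g_I(y_I(p))\,g_{I'}(y_{I'}(p))\big].
\]
The matrix $\Xi$ is the Gram matrix of distinct multilinear monomials in independent Bernoulli$(1-\gamma)$ variables. So its least eigenvalue $\beta$ is positive. Neither $\beta$ nor the size of the matrices depends on $q$. Applying Lemma~\ref{lem:glue} to arbitrary scalar multiples of the $g_I$ shows that $\Gamma+\eta\operatorname{diag}(\Gamma)$ is positive semidefinite, for some $\eta=o(1)$ independent of $g$. The diagonal entries of $\Xi$ are at most $1$, and so for large $q$,
\[
\operatorname{tr}(\Xi\Gamma)\ge\operatorname{tr}\big(\Xi(\Gamma+\eta\operatorname{diag}\Gamma)\big)-\eta\operatorname{tr}\Gamma\ge(\beta-\eta)\operatorname{tr}\Gamma\ge0 .
\]

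For the last claim, expand $F=\sum_{I'\subseteq I}\xi_{I'}F_{I'}$. By inclusion--exclusion, $|F_{I'}|\le16$. In the formula for $\pE_0F$, replace each $\mu_{\ip{I'}}$ by $\mu_{\ip I}$. By Lemma~\ref{lem:local}(a) this costs $O(\nu)$. The result is the true expectation of $F$ when we draw $p\sim\mu_{\ip I}$ and erase each entry of $y_I(p)$ independently with probability $\gamma$. With probability at least $(1-\gamma)^4$ nothing is erased.
\end{proof}

The second step turns a list $\omega$ into a random transversal. Fix a default element of each $Y_u$. Let $\bar\omega_u$ be $\omega_u$, or the default if $\omega_u=\bot$. For $x\in X$ define the degree-one function
\[
P_x(\omega):=\E_{u\in\F^r}\,\chi_{\bar\omega_u}(x).
\]
Since $\tau(\bar\omega_u)=u$, we have $P_{x+\tau^\top v}=\E_u\,\chi_{\bar\omega_u}(x)(-1)^{\ip{u,v}}$. These are the Fourier coefficients of a $\pm1$-valued function of $u$. By Parseval's identity,
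\begin{equation}\label{eq:parseval}
\sum_{x\in\Phi}P_x(\omega)^2=1\qquad\text{for every fiber $\Phi$ and every $\omega\in\Omega$.}
\end{equation}
Let $\mathcal D_\omega$ be the distribution on transversals that treats the fibers independently and picks $x$ from its fiber with probability $P_x(\omega)^2$. Define
\[
\pE\,g:=\pE_0\big[\E_{S\sim\mathcal D_\omega}\,g(S)\big].
\]
If $g$ has degree at most $2t$, then the inner expectation has degree at most $4t\le2L$ in $\omega$, so this makes sense.

\begin{proof}[Proof of Theorem~\ref{thm:sse}(ii)]
\emph{Positivity.} Clearly $\pE\,1=1$. Let $g$ have degree at most $t$. For a set $J$ of fibers and a choice $x_J$ of one vertex in each, put
\[
g^{J}_\omega(x_J):=\sum_{J'\subseteq J}(-1)^{|J\sm J'|}\,\E_{\mathcal D_\omega}[g\mid x_{J'}],
\]
where conditioning means fixing the choices in $J'$ and averaging over the others. These are the components of the orthogonal (Efron--Stein) decomposition of $g$ under the product measure $\mathcal D_\omega$. They vanish for $|J|>t$. Hence
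\[
\E_{\mathcal D_\omega}\,g^2=\sum_{|J|\le t}\ \sum_{x_J}\Big(g^J_\omega(x_J)\prod_{\Phi\in J}P_{x_\Phi}(\omega)\Big)^2 .
\]
For fixed $x_J$, the function $g^J_\omega(x_J)$ has degree at most $2t$ in $\omega$. So the right side is a sum of squares of functions of degree at most $3t=L$, and $\pE\,g^2\ge0$.

\emph{Value.} If $x$ and $x'$ lie in different fibers, then $\pE[s_xs_{x'}]=\pE_0[P_x^2P_{x'}^2]$. If they lie in the same fiber, then $\pE[s_xs_{x'}]\ge0\ge\pE_0[P_x^2P_{x'}^2]-1$, because \eqref{eq:parseval} makes $1-P_x^2P_{x'}^2$ a sum of squares of functions of degree two. A step $x\to x+e$ stays in its fiber only if $e$ is in the row space of $h$. This has probability at most $2^{\ell+r}(1-\rho)^{m}=o(1)$. Therefore
\[
\frac1n\,\pE\,A(S,S)\ge\E_{x,e}\,\pE_0[P_x^2P_{x+e}^2]-o(1)=\E_{u_1,\dots,u_4}\,\pE_0F_{u_1,\dots,u_4}-o(1),
\]
where expanding the four factors and averaging over $x$ and $e$ gives
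\[
F_{u_1,\dots,u_4}(\omega)=\mathbf 1\big[\bar\omega_{u_1}+\bar\omega_{u_2}+\bar\omega_{u_3}+\bar\omega_{u_4}=0\big]\,(1-2\rho)^{|\bar\omega_{u_3}+\bar\omega_{u_4}|}.
\]
Applying $\tau$ shows that this function is identically zero unless $u_1+\dots+u_4=0$, which happens with probability $\delta$. In that case, linearity of $u\mapsto y_u(p)$ shows that its value on the vectors $y_{u_i}(p)$ is at least $(1-2\rho)^B\ge1-\eps/4$. By Lemma~\ref{lem:erase},
\[
\frac1n\,\pE\,A(S,S)\ge\delta\,(1-\gamma)^4(1-\eps/4)-o(1)\ge\delta(1-\eps/2)-o(1).
\]
This exceeds $(1-\eps)\delta$ for large $q$.
\end{proof}

\begin{proof}[Proof of Corollary~\ref{cor:ug}]
The variables are the fibers, and the labels of a fiber are its vertices. A random constraint picks a uniform fiber $\Phi$ and a step $e$, and uses the bijection $x\mapsto x+e$ from $\Phi$ to $\Phi+e$. A labeling is a transversal $S$, and its value is $A(S,S)/|S|$. The expansion of a set of variables is the expansion of the union of its fibers. Now apply the two parts of Theorem~\ref{thm:sse}.
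\end{proof}

\subsection{From Small Sets to \texorpdfstring{$k$}{k}-cuts}

Making every vertex of a set into its own part is twice as cheap when the edges stay inside the set as when they leave it. This is the idea of Manurangsi's reduction~\cite{Man18}, and it remains to check that it respects the relaxation.

\Main*

\begin{proof}
We prove the bound with $2-8\eps$ for $\eps\in(0,1/4)$, which suffices. Apply Theorem~\ref{thm:sse} at level $3t$. Let $G$ be the complete graph with weights $w(uv)=A(u,v)+\eps/n$, and let $k=\delta n+1$.

\emph{The optimum.} Take any $k$-cut, and let $S$ be the complement of its largest part. Then $|S|\ge\delta n$. If $|S|\le\sqrt\delta\,n$, the edges leaving $S$ weigh at least $(1-\eps)\delta n$. Otherwise, every vertex has more than $\sqrt\delta\,n$ vertices outside its own part, and the cut weighs at least $\eps\sqrt\delta\,n/2\ge\delta n$. So $\lambda_k\ge(1-\eps)\delta n$.

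\emph{Feasibility.} Given a transversal $S$, give color $i$ to its vertex in the $i$th fiber, and color $k$ to all vertices outside $S$. The color of a vertex depends on one fiber. So this substitution does not increase degrees, and $\pE$ becomes a pseudo-expectation on colorings. We have $z_{uv}=s_u+s_v-s_us_v$ for $u\ne v$. The constraints of type (a) become nonnegative constants.

For type (b), fix a spanning tree $F$ and two distinct vertices $v_0,v_1$ of one fiber. For $i\in\{0,1\}$ and $e\in F$, let $v_i(e)$ be the endpoint of $e$ farther from $v_i$ in $F$. Put
\[
N_i:=\sum_{e\in F}\big(z_e-s_{v_i(e)}\big)=\sum_{e\in F}z_e-(k-1)+s_{v_i}.
\]
Every summand $z_e-s_{v_i(e)}$ is nonnegative. Since $s_{v_0}s_{v_1}=0$, the constraint equals $s_{v_0}N_1+(1-s_{v_0})N_0$. This is a sum of nonnegative functions of at most three fibers each, and each of those is the square of a function of the same fibers. So if $\pi$ is a product of $j$ constraints and $g$ has degree at most $t-j$, then $g^2\pi$ is a sum of squares of functions of degree at most $3t$. Hence $\pE[g^2\pi]\ge0$.

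\emph{Cost.} On every transversal,
\[
\sum_e w(e)z_e=(1+\eps)\delta n-\frac12A(S,S)-\frac{\eps\delta^2n}2-\frac12\sum_v\Big(A(v,v)+\frac\eps n\Big)s_v .
\]
As $\pE\,s_v\ge0$, we get $\sos_t(G,k)\le(1+\eps)\delta n-\frac12(1-\eps)\delta n=\frac12(1+3\eps)\delta n$. Finally, $2(1-\eps)/(1+3\eps)\ge2-8\eps$.
\end{proof}

\section{Codes and Triangles}\label{sec:extremal}

Here we prove the extremal bound. The argument uses nothing about $C$ beyond the stated hypothesis.

\Ext*

We fix the constants
\[
\alpha=\frac\theta8,\qquad s=\Big\lceil\frac{2K+1}\alpha\Big\rceil,\qquad Z=\exp\Big(\frac{3s/\alpha+1}{\alpha}\Big),\qquad W_0=\frac{3KZ}\alpha .
\]
In this section the \emph{syndrome} $\sigma(x)$ is the coset of $x$ in $\F^m/C$.

\subsection{Popular Coordinates}

Order $[m]$ uniformly at random. Let $R$ consist of the first $j$ coordinates, where $j$ is uniform in $\{0,\dots,\lceil\alpha m\rceil-1\}$. Each coordinate lies in $R$ with probability at most $\alpha$. The set $R$ is independent of all the random words below.

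Let $a$ be a random subset of $[m]$ of size at most $W$, and write $a_R=a\cap R$. Its \emph{popular coordinates} are
\[
T_a:=\big\{i\in[m]:\Pr[i\in a\mid R,a_R]\ge1/Z\big\}.
\]
This set is determined by $(R,a_R)$. It has size at most $ZW$, since the conditional probabilities sum to at most $W$. Our first lemma says that a set carrying limited information about $a$ can contain few of the unpopular coordinates of $a$. The use of the chain rule along a random order is borrowed from correlation rounding~\cite{RT12}.

\begin{lemma}\label{lem:popular}
Let $a,a'$ be jointly distributed sets of size at most $W$, with $I(a;a')\le3sW$. Then $\E\,|(a\cap a')\sm T_a|\le\alpha W$.
\end{lemma}

\begin{proof}
Apply the chain rule to the first $\lceil\alpha m\rceil$ coordinates of the random order. Given $R$, the next coordinate in the order is uniform outside $R$. Writing $a_i$ for the $i$th bit of $a$, we get
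\begin{equation}\label{eq:chain}
\sum_{i\in[m]}I(a';a_i\mid R,a_R)\le\frac m{\lceil\alpha m\rceil}\,I(a;a')\le\frac{3sW}\alpha .
\end{equation}
Now condition on a value of $(R,a_R)$, and take $i\notin T_a$. We use the standard inequality $\mathrm{KL}(P\|P')\ge\E_PF-\ln\E_{P'}e^F$, with divergence in nats. Let $P$ be the joint law of $(a_i,a_i')$, let $P'$ be the product of its marginals, and let $F=a_ia_i'\ln Z$. Then the mutual information of the two bits is at least
\[
\ln Z\cdot\Pr[i\in a\cap a']-Z\Pr[i\in a]\Pr[i\in a']\ \ge\ \ln Z\cdot\Pr[i\in a\cap a']-\Pr[i\in a'].
\]
The information in bits is at least the information in nats. Sum over $i\notin T_a$, average over $(R,a_R)$ and use \eqref{eq:chain}. This gives $\ln Z\cdot\E|(a\cap a')\sm T_a|\le(3s/\alpha+1)W$, as required.
\end{proof}

\subsection{Splitting a Word}

The next lemma is the main step. If a subset of $a$ has a low-entropy syndrome, then $a$ nearly determines that subset away from the popular coordinates.

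\begin{lemma}\label{lem:split}
Let $x\subseteq a$ be jointly distributed sets with $|a|\le W$ and $H(\sigma(x))\le3W$. Then
\[
H(x\sm T_a\mid a,R)\le2\alpha W+2K.
\]
\end{lemma}

\begin{proof}
Given $a$, draw $x^1,\dots,x^s$ independently from the conditional law of $x$. Let $\Sigma=(\sigma(x^1),\dots,\sigma(x^s))$. Next draw a copy $(a',\tilde x^1,\dots,\tilde x^s)$ of $(a,x^1,\dots,x^s)$, conditionally independent of it given $\Sigma$. Then $I(a;a')\le H(\Sigma)\le3sW$, so Lemma~\ref{lem:popular} applies.

The sets $x^i$ and $\tilde x^i$ have the same syndrome. So each $x^i+\tilde x^i$ is a codeword supported on $a\cup a'$. As $|a\cup a'|\le2W$, these codewords span a space of dimension at most $2K$. Deleting the coordinates of $a'$ is a linear map, and it sends $x^i+\tilde x^i$ to $x^i\sm a'$. Hence the $s$ sets $x^i\sm a'$ also span a space of dimension at most $2K$.

Given $a$ and $R$, we can now specify the tuple $(x^1\sm T_a,\dots,x^s\sm T_a)$ in three stages.
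\begin{enumerate}
\item Specify $a\cap a'$. This takes at most $W$ bits.
\item Specify $2K$ subsets of $a$ whose span contains all the sets $x^i\sm a'$, and then the coefficients of each $x^i\sm a'$. This takes at most $2KW+2Ks$ bits.
\item Specify each $x^i$ on the set $(a\cap a')\sm T_a$, which is now known. By Lemma~\ref{lem:popular}, this takes at most $s\alpha W$ bits on average.
\end{enumerate}
The entries of the tuple are independent and identically distributed given $(a,R)$. So
\[
s\,H(x\sm T_a\mid a,R)\le(2K+1)W+2Ks+s\alpha W,
\]
and the lemma follows from the choice of $s$.
\end{proof}

\subsection{Counting Triangles}

\begin{proof}[Proof of Theorem~\ref{thm:ext}]
We first pass to entropy in the standard way (see, e.g.,~\cite{Fri04}). We may assume that each $f_i$ is nonnegative with $\sum_af_i(a)^2=1$, and that the sum $\Lambda$ to be bounded is positive. Draw a triangle $Q=(a,b,c)$ with probability $f_1(a)f_2(b)f_3(c)/\Lambda$. Gibbs' inequality gives $\E\log_2f_1(a)^2\le-H(a)$, and likewise for $b$ and $c$. Therefore
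\[
\log_2\Lambda\le\Delta:=H(Q)-\tfrac12\big(H(a)+H(b)+H(c)\big),
\]
and we must show that $\Delta\le\theta W$.

Each coordinate lies in none or in exactly two of $a,b,c$. So the sets $x=c\cap a$, $y=a\cap b$ and $z=b\cap c$ are disjoint, and
\[
a=x+y,\qquad b=y+z,\qquad c=z+x .
\]
Since $a,b,c\in C$, the three sets $x,y,z$ have a common syndrome, which we call $\sigma$. Below, $\sum_{\rm cyc}$ runs over the three simultaneous cyclic shifts of $(a,b,c)$ and $(x,y,z)$.

\emph{Case 1: $H(\sigma)>3W$.} Apply Shearer's inequality conditionally on $\sigma$. Each of $x,y,z$ determines $\sigma$, so it reads
\[
H(Q)-H(\sigma)\le\tfrac12\sum_{\rm cyc}\big(H(x,y)-H(\sigma)\big).
\]
Also $H(x,y)\le H(a)+W$. Hence $\Delta\le\frac12(3W-H(\sigma))<0$.

\emph{Case 2: $H(\sigma)\le3W$.} Let $Q_R=(a_R,b_R,c_R)$, and write
\[
H(Q)=H(Q_R\mid R)+H(Q\mid R,Q_R).
\]
For the first term we can afford to pay for the splits. Since $\E|a_R|\le\alpha W$, Shearer's inequality gives
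\begin{equation}\label{eq:first}
H(Q_R\mid R)\le\tfrac12\sum_{\rm cyc}H(x_R,y_R\mid R)\le\tfrac12\sum_{\rm cyc}\big(H(a_R\mid R)+\alpha W\big).
\end{equation}

For the second term, let $T=T_a\cup T_b\cup T_c$. This set is determined by $(R,Q_R)$, and $|T|\le3ZW$. So $\dim(C\cap\F^T)\le3KZ$. Once $x\sm T$, $y\sm T$ and $z\sm T$ are known, there are thus at most $2^{3KZ}$ choices for each of $a$ and $b$, and these two words determine $c$. Using Shearer's inequality a third time,
\[
H(Q\mid R,Q_R)\le6KZ+\tfrac12\sum_{\rm cyc}H(x\sm T,\,y\sm T\mid R,Q_R).
\]
Given $T$, the pair $(x\sm T,y\sm T)$ is determined by $a$ and $x\sm T_a$. Conditioning on less can only increase entropy, so
\[
H(x\sm T,\,y\sm T\mid R,Q_R)\le H(a\mid R,a_R)+H(x\sm T_a\mid a,R).
\]
Lemma~\ref{lem:split} bounds the last term, and we obtain
\begin{equation}\label{eq:second}
H(Q\mid R,Q_R)\le6KZ+\tfrac12\sum_{\rm cyc}\big(H(a\mid R,a_R)+2\alpha W+2K\big).
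\end{equation}

Add \eqref{eq:first} and \eqref{eq:second}, and use $H(a_R\mid R)+H(a\mid R,a_R)=H(a)$. For $W\ge W_0$ this gives
\[
\Delta\le\tfrac92\alpha W+3K+6KZ\le\tfrac92\alpha W+3\alpha W\le\theta W. \qedhere
\]
\end{proof}

{\small
\begin{thebibliography}{BBHKSZ12}

\bibitem[BBHKSZ12]{BBHKSZ12}
B.~Barak, F.~Brand\~ao, A.~Harrow, J.~Kelner, D.~Steurer, and Y.~Zhou.
Hypercontractivity, sum-of-squares proofs, and their applications. In \emph{STOC}, 2012.

\bibitem[BBKSS21]{BBKSS21}
M.~Bafna, B.~Barak, P.~Kothari, T.~Schramm, and D.~Steurer.
Playing unique games on certified small-set expanders. In \emph{STOC}, 2021.

\bibitem[BCGVZ12]{BCGVZ12}
A.~Bhaskara, M.~Charikar, V.~Guruswami, A.~Vijayaraghavan, and Y.~Zhou.
Polynomial integrality gaps for strong SDP relaxations of densest $k$-subgraph. In \emph{SODA}, 2012.

\bibitem[BCK15]{BCK15}
B.~Barak, S.~O. Chan, and P.~Kothari.
Sum of squares lower bounds from pairwise independence. In \emph{STOC}, 2015.

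\bibitem[BGH$^+$15]{BGHMRS15}
B.~Barak, P.~Gopalan, J.~H{\aa}stad, R.~Meka, P.~Raghavendra, and D.~Steurer.
Making the long code shorter. \emph{SIAM J. Comput.}, 44(5), 2015.

\bibitem[BS14]{BS14}
B.~Barak and D.~Steurer.
Sum-of-squares proofs and the quest toward optimal algorithms. In \emph{Proc. ICM}, 2014.

\bibitem[CGFS86]{CGFS86}
F.~Chung, R.~Graham, P.~Frankl, and J.~Shearer.
Some intersection theorems for ordered sets and graphs. \emph{J. Combin. Theory Ser. A}, 43(1), 1986.

\bibitem[CQX20]{CQX20}
C.~Chekuri, K.~Quanrud, and C.~Xu.
LP relaxation and tree packing for minimum $k$-cut. \emph{SIAM J. Discrete Math.}, 34(2), 2020. arXiv:1808.05765.

\bibitem[Fri04]{Fri04}
E.~Friedgut.
Hypergraphs, entropy, and inequalities. \emph{Amer. Math. Monthly}, 111(9), 2004.

\bibitem[GHLL22]{GHLL22}
A.~Gupta, D.~G. Harris, E.~Lee, and J.~Li.
Optimal bounds for the $k$-cut problem. \emph{J. ACM}, 69(1), 2022. arXiv:2005.08301.

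\bibitem[GLL18]{GLL18}
A.~Gupta, E.~Lee, and J.~Li.
An FPT algorithm beating 2-approximation for $k$-cut. In \emph{SODA}, 2018.

\bibitem[GLL20]{GLL20}
A.~Gupta, E.~Lee, and J.~Li.
The Karger-Stein algorithm is optimal for $k$-cut. In \emph{STOC}, 2020. arXiv:1911.09165.

\bibitem[Gri01]{Gri01}
D.~Grigoriev.
Linear lower bound on degrees of Positivstellensatz calculus proofs for the parity. \emph{Theoret. Comput. Sci.}, 259, 2001.

\bibitem[GSZ14]{GSZ14}
V.~Guruswami, A.~K. Sinop, and Y.~Zhou.
Constant factor Lasserre integrality gaps for graph partitioning problems. \emph{SIAM J. Optim.}, 24(4), 2014.

\bibitem[KN06]{KN06}
S.~Khot and A.~Naor.
Nonembeddability theorems via Fourier analysis. \emph{Math. Ann.}, 334, 2006.

\bibitem[KS96]{KS96}
D.~R. Karger and C.~Stein.
A new approach to the minimum cut problem. \emph{J. ACM}, 43(4), 1996.

\bibitem[KV15]{KV15}
S.~Khot and N.~Vishnoi.
The unique games conjecture, integrality gap for cut problems and embeddability of negative-type metrics into $\ell_1$. \emph{J. ACM}, 62(1), 2015.

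\bibitem[LSS20]{LSS20}
D.~Lokshtanov, S.~Saurabh, and V.~Surianarayanan.
A parameterized approximation scheme for min $k$-cut. In \emph{FOCS}, 2020. arXiv:2005.00134.

\bibitem[LV26]{LV26}
J.~Li and T.~Vaughn.
Faster minimum $k$-cut I: Simple and sparse weighted graphs. arXiv:2609.27781, 2026.

\bibitem[Man18]{Man18}
P.~Manurangsi.
Inapproximability of maximum biclique problems, minimum $k$-cut and densest at-least-$k$-subgraph from the small set expansion hypothesis. \emph{Algorithms}, 11(1), 2018.

\bibitem[NR01]{NR01}
J.~Naor and Y.~Rabani.
Tree packing and approximating $k$-cuts. In \emph{SODA}, 2001.

\bibitem[Ope26a]{OAI26a}
OpenAI. The Unique Games Theorem. Preprint, \texttt{github.com/openai/math}, 2026.

\bibitem[Ope26b]{OAI26b}
OpenAI. Constant-factor hardness of uniform sparsest cut. Preprint, \texttt{github.com/openai/math}, 2026.

\bibitem[RS09]{RS09}
P.~Raghavendra and D.~Steurer.
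Integrality gaps for strong SDP relaxations of unique games. In \emph{FOCS}, 2009.

\bibitem[RS10]{RS10}
P.~Raghavendra and D.~Steurer.
Graph expansion and the unique games conjecture. In \emph{STOC}, 2010.

\bibitem[RT12]{RT12}
P.~Raghavendra and N.~Tan.
Approximating CSPs with global cardinality constraints using SDP hierarchies. In \emph{SODA}, 2012.

\bibitem[Sch08]{Sch08}
G.~Schoenebeck.
Linear level Lasserre lower bounds for certain $k$-CSPs. In \emph{FOCS}, 2008.

\bibitem[SV95]{SV95}
H.~Saran and V.~V. Vazirani.
Finding $k$ cuts within twice the optimal. \emph{SIAM J. Comput.}, 24(1), 1995.

\bibitem[Vau26]{Vau26}
T.~Vaughn.
Faster minimum $k$-cut II: Improved randomized and deterministic algorithms for weighted graphs. arXiv:2609.27797, 2026.

\end{thebibliography}
}

\appendix
\section{Omitted Proofs}\label{app}

\begin{proof}[Proof of Lemma~\ref{lem:maps}]
Choose $\kappa$ uniformly at random, and fix $U$ and $u$ as in (P1). Each $j\in[B]$ lies in $\kappa(u)\sm J(U)$ independently with probability $2^{-\dim U-1}\ge2^{-D}$. So this set has expected size at least $2d$. By the Chernoff bound, its size is less than $d$ with probability at most $\exp(-d/4)=\exp(-2Dr)$. There are at most $2^{Dr}$ pairs $(U,u)$, so some $\kappa$ satisfies (P1).

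Next choose $h$ uniformly at random. We show that (P2) and (P3) each hold with probability $1-o(1)$.

For nonzero $z\in\F^{\ell+r}$, let $b_j(z)=\E_{p\in[q]}(-1)^{\ip{z,h(e_{j,p})}}$. For fixed $z$ these variables are independent over $j$. Each is an average of $q$ independent signs, so $\E|b_j(z)|\le q^{-1/2}$. By Fourier inversion, the relative error in (P2) for a set $J$ is at most $\sum_{z\ne0}\prod_{j\in J}|b_j(z)|$. The sum of these bounds over all $J$ with $|J|\ge d$ has expectation at most
\[
2^B\,2^{\ell+r}\,q^{-d/2}=2^{B+r}q^{-d/4}=o(1/q).
\]
Markov's inequality gives (P2).

If (P3) fails, then some set $T$ of size $i\le3ZW$ supports $j$ linearly independent codewords, where $4i/d<j\le i$. Any $j$ independent vectors all lie in $C$ with probability $2^{-j\ell}=q^{-jd/4}$. So for each pair $(i,j)$, the failure probability is at most
\[
(Bq)^i\,2^{ij}\,q^{-jd/4}=o(1).
\]
The number of pairs $(i,j)$ does not depend on $q$, so (P3) holds with probability $1-o(1)$.
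\end{proof}

\end{document}
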